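\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\PP{\mathbb P}
\def\EE{\mathbb E}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cH{\mathcal H}
\def\eps{\varepsilon}

\begin{document}

\title[Cutoff for the Margulis--Gabber--Galil expanders]
{Cutoff and the sharp eigenvalue bound for the Margulis--Gabber--Galil expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine to first order the mixing time and the second eigenvalue of the Margulis--Gabber--Galil expanders. These are the $8$-regular graphs on $(\Z/n\Z)^2$ defined by two shears and two unit translations. The simple random walk has cutoff in total variation at time $2\log n/(\chi+\frac14\log 3)$, where $\chi$ is the Lyapunov exponent of the shears. This holds from the worst starting point and as $n\to\infty$ through all integers. The last step of the proof uses the spectral gap, and we also show that the classical bound $5\sqrt2$ for the nontrivial eigenvalues can be replaced by $4\sqrt3$, which is the exact limit of the second eigenvalue.
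\end{abstract}

\maketitle

\section{Introduction}

One reason for the usefulness of expander graphs is that random walks on them reach equilibrium in logarithmic time. The first explicit expanders were built by Margulis \cite{Ma}, and Gabber and Galil \cite{GG} made the estimates effective. We consider the standard version of this family, as given in \cite[Section 8]{HLW}. Let $e_1,e_2$ be the canonical basis and
\[
S_1=\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad
S_2=\begin{pmatrix}1&0\\2&1\end{pmatrix}.
\]
The graph $G_n$ has vertex set $(\Z/n\Z)^2$, and $x$ is joined to
\[
S_ix,\qquad S_ix+e_i,\qquad S_i^{-1}x,\qquad S_i^{-1}x-e_i,\qquad i=1,2.
\]
Loops and multiple edges are kept. The simple random walk on $G_n$ is the reduction modulo $n$ of
\begin{equation}\label{walk}
X_j=A_jX_{j-1}+b_j,\qquad (A_j,b_j)=(S_i^{\pm1},\pm\beta_je_i),
\end{equation}
where at every step the index $i$, the common sign and the bit $\beta_j\in\{0,1\}$ are independent and uniform. Let $t_n(\eps)$ be the least $k$ such that, for every starting point, the law of $X_k$ modulo $n$ is within $\eps$ of the uniform law in total variation. There is \emph{cutoff} if $t_n(\eps)/t_n(1-\eps)\to1$ for all $\eps\in(0,1)$.

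Expansion alone does not decide whether there is cutoff. Lubetzky and Sly proved cutoff for random regular graphs \cite{LS1}, and they designed expanders with and without it \cite{LS2}. Lubetzky and Peres \cite{LP} proved it for Ramanujan graphs. Bordenave and Lacoin \cite{BL} extended this to spectrally optimal Schreier graphs of groups with the rapid decay property. See also \cite{Sa} for an entropic characterization of cutoff on expanders and \cite{Al} for long-range expanders. Among affine recursions, the best understood is the process $X_j=2X_{j-1}+b_j$ of \cite{CDG}. Eberhard and Varj\'u \cite{EV} found its cutoff time for almost all odd moduli, and in that case there are exceptional moduli.

For $G_n$ itself, let $\lambda_2(G_n)$ be the second largest adjacency eigenvalue, and let $\lambda(G_n)$ be the norm of the adjacency operator on functions of mean zero. The classical estimate, which goes back to Jimbo and Maruoka \cite{JM}, is
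\[
\lambda(G_n)\le5\sqrt2,
\]
see \cite[Theorem 8.2]{HLW}. Together with the lower bound valid for all $8$-regular graphs, it places $t_n(\eps)/\log n$ between $1.3$ and $8.2$ for large $n$. As far as we know, the existence of cutoff, the asymptotic mixing time and the limit of the second eigenvalue have all remained open. The purpose of this paper is to settle these questions.

We begin with the eigenvalue.

\begin{theorem}\label{teo.eig}
For every $n\ge2$ we have $\lambda(G_n)<4\sqrt3$. Moreover,
\[
\lim_{n\to\infty}\lambda_2(G_n)=4\sqrt3 .
\]
\end{theorem}

The mixing time is expressed through the Lyapunov exponent and the entropy of the linear part of \eqref{walk},
\[
\chi=\lim_{t\to\infty}\frac1t\,\EE\log\|A_t\cdots A_1\|,\qquad h=\frac12\log3 .
\]
Our main result is the following.

\begin{theorem}\label{teo.cutoff}
Let $H=\chi+h/2$. For every $\eps\in(0,1)$,
\[
\lim_{n\to\infty}\frac{t_n(\eps)}{\log n}=\frac2H .
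\]
In particular, the simple random walk on $G_n$ has cutoff.
\end{theorem}

\begin{remark}
No modulus and no starting point is excluded, and the origin is asymptotically a worst starting point. Lemma~\ref{lem.chi} gives $3.3<2/H<3.7$. We do not estimate the cutoff window beyond $o(\log n)$.
\end{remark}

\begin{remark}
The results of \cite{LP,BL} do not apply here. By Theorem~\ref{teo.eig} the graphs stay away from the Ramanujan bound $2\sqrt7$. The affine group behind \eqref{walk} contains solvable subgroups of exponential growth, so it does not have rapid decay. Even the sharp eigenvalue only yields $t_n(\eps)\le(6.95\ldots+o(1))\log n$.
\end{remark}

As a direct consequence of Theorem~\ref{teo.eig}, at least $(4-2\sqrt3)|W|$ edges leave every set $W$ of at most $n^2/2$ vertices.

The lower bound in Theorem~\ref{teo.cutoff} is a counting argument. For the upper bound we follow the density of the law of $X_k$, near the walker, at all scales at once. The shears bring irregularities from fine scales up to coarse ones, and the translations smooth the law along one direction only. Two dimensions govern this competition: the dimension $\delta$ of the random contracting direction, and a lower bound $\alpha$ for the dimension of the accumulated translations. We show that $\alpha+\delta>3/2$, and that this inequality is enough to propagate the optimal density bound.

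Section~\ref{sec.eig} contains the proof of Theorem~\ref{teo.eig}. In Section~\ref{sec.prelim} we study the random matrices and the translations, and in Section~\ref{sec.dens} we prove four estimates for local densities. Theorem~\ref{teo.cutoff} is proved in Section~\ref{sec.mix}.

\section{The second eigenvalue. Proof of Theorem~\ref{teo.eig}}\label{sec.eig}

We first recall the ternary tree attached to the shears. The \emph{size} of a row vector $y\in\Z^2$ is the pair $(p,q)=(\max|y_i|,\min|y_i|)$. If $p>q>0$, three of the four vectors $yS_i^{\pm1}$ have sizes
\begin{equation}\label{children}
(p+2q,q),\qquad(2p+q,p),\qquad(2p-q,p),
\end{equation}
and the fourth has maximum norm less than $p$. We call the first three the \emph{children} of $y$. Their sizes satisfy the same strict inequalities, so $y$ is the only smaller neighbour of each child. Hence the descendants of $y$ form a ternary tree.

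The upper bound uses the Fourier reduction and the weighted arithmetic--geometric mean inequality of \cite{GG,JM}. The new point is a weight that depends on the midpoint of the edge. The lower bound uses geometric weights on successive images of a set, as in \cite{Ni} for trees and \cite{IRS} for an expansive linear map.

\begin{proof}[Proof of Theorem~\ref{teo.eig}]
For a row vector $\xi\in(n^{-1}\Z/\Z)^2$ let $\phi_\xi(x)=e^{2\pi\mathrm i\xi x}$. These functions are an orthonormal basis for the uniform probability. The adjacency operator is $\mathcal A=\sum_{i=1}^2(U_i+U_i^*)$, where
\begin{equation}\label{fourier}
U_i\phi_\xi=(1+e^{2\pi\mathrm i\xi_i})\phi_{\xi S_i}.
\end{equation}

\textbf{Step I. Upper bound.} Define $\vartheta$ on $\R/\Z$ by $\vartheta(0)=1$ and $\vartheta(t)=w/\sqrt3$ for $0<t<1$, with $w=w(t)$ given by the table
\[
\begin{array}{c|ccccc}
\cos\pi t&(\frac25,1)&(0,\frac25]&0&[-\frac25,0)&(-1,-\frac25)\\[3pt]\hline
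w&1&3/2&\sqrt3&2&3\\
(w+1)(w+3)&8&45/4&6+4\sqrt3&15&24
\end{array}
\]
Then $\vartheta(t)\vartheta(-t)=1$ and $1/\sqrt3\le\vartheta\le\sqrt3$. In each column,
\begin{equation}\label{table}
(w+1)(w+3)(1+\cos\pi t)<16 .
\end{equation}

Let $f\neq0$ have mean zero and put $u(\xi)=|\langle f,\phi_\xi\rangle|$, so that $u(0)=0$. Denote by $x,y\in[0,1/2]$ the distances from $\xi_1,\xi_2$ to $\Z$. By \eqref{fourier},
\[
|\langle\mathcal Af,f\rangle|\le4\sum_\xi u(\xi)\big[u(\xi_1,\xi_2+2x)\cos\pi x+u(\xi_1+2y,\xi_2)\cos\pi y\big].
\]
Apply $2uu'\le\vartheta u^2+\vartheta^{-1}u'^2$, with $\vartheta(\xi_2+x)$ in the first product and $\vartheta(\xi_1+y)$ in the second. Since $\vartheta(x+\xi_2)+\vartheta(x-\xi_2)$ is even in $\xi_2$, we obtain
$|\langle\mathcal Af,f\rangle|\le2\sum_\xi W(x,y)u(\xi)^2$, where
\[
W(x,y)=[\vartheta(x+y)+\vartheta(x-y)]\cos\pi x+[\vartheta(x+y)+\vartheta(y-x)]\cos\pi y .
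\]
It suffices to show that $W<2\sqrt3$ when $(x,y)\ne(0,0)$. We may assume that $x\le y$ and that $t=x+y<1$, because $W$ is symmetric and $W(\frac12,\frac12)=0$. The convex function $c\mapsto c\cos\pi x+c^{-1}\cos\pi y$ attains its maximum over $[1/\sqrt3,\sqrt3]$ at $\sqrt3$. Therefore
\[
\sqrt3\,W\le(w+3)\cos\pi x+(w+1)\cos\pi y\le\big|(w+3)e^{\mathrm i\pi x}+(w+1)e^{-\mathrm i\pi y}\big| .
\]
The square of the right hand side is $4+2(w+1)(w+3)(1+\cos\pi t)$, which is less than $36$ by \eqref{table}.

\textbf{Step II. Lower bound.} Let $E_j$ be the $j$-th generation of descendants of $(1,2)$, and let $J=\lfloor\log_3\sqrt n\rfloor$. The vectors in $E_0,\dots,E_J$ have maximum norm at most $2\sqrt n$, so for large $n$ they are distinct and nonzero modulo $n$. The function
\[
f=\sum_{j=0}^J3^{-j/2}\sum_{m\in E_j}\phi_{m/n}
\]
has mean zero and $\|f\|^2=J+1$. All coefficients in \eqref{fourier} have nonnegative real part, and along our tree this real part is $2-O(1/n)$. There are $3^{j+1}$ edges between $E_j$ and $E_{j+1}$, each counted in both directions. Thus
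\[
\lambda_2(G_n)\ge\frac{\langle\mathcal Af,f\rangle}{\|f\|^2}\ge\big(4\sqrt3-O(1/n)\big)\frac J{J+1},
\]
which tends to $4\sqrt3$.
\end{proof}

\section{Properties of the random matrices and of the translations}\label{sec.prelim}

Extend $(A_j,b_j)$ to an independent sequence indexed by $j\in\Z$. We use the following known facts.

The matrices $S_1,S_2$ generate a free group, and $A_1\cdots A_t$ is the simple random walk on it. This walk has speed $1/2$ and converges to a uniformly distributed infinite reduced word. If $p_t$ is its law, the Shannon theorem \cite[Theorem 2.1]{KV} gives, almost surely,
\begin{equation}\label{shannon}
p_t(A_t\cdots A_1)=e^{-ht+o(t)} .
\end{equation}

By the theorems of Furstenberg and Oseledets (see \cite[Section 3]{HS}), $\chi>0$. Almost surely, $\|A_t\cdots A_1\|$, $\|A_1\cdots A_t\|$ and $|yA_1\cdots A_t|$, for a fixed row vector $y\ne0$, are all $e^{\chi t+o(t)}$. Moreover, there are unit vectors $\theta_k^+$, depending on $(A_j)_{j>k}$, and $\theta_k^-$, depending on $(A_j)_{j\le k}$, such that
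\begin{equation}\label{osel}
|A_{k+t}\cdots A_{k+1}\theta_k^+|=e^{-\chi t+o(t)},\qquad
|(A_k\cdots A_{k-t+1})^{-1}\theta_k^-|=e^{-\chi t+o(t)} .
\end{equation}
Since $A_j$ and $A_j^{-1}$ have the same law, both directions are distributed according to the stationary measure $\omega$ on the projective line. This measure has no atoms. The dimension formula of Hochman and Solomyak \cite[Theorem 1.1]{HS} holds for finitely many algebraic matrices that generate an unbounded, totally irreducible subgroup of $SL_2(\R)$. Here it states that, for $\omega$-almost every $\theta$,
\begin{equation}\label{dim}
\lim_{\eps\to0}\frac{\log\omega(B(\theta,\eps))}{\log\eps}=\min\{1,\delta\},\qquad\text{where }\delta=\frac h{2\chi}.
\end{equation}

\begin{lemma}\label{lem.chi}
We have $h/2\le\chi\le\frac16\log(3+3\sqrt2)$.
\end{lemma}

\begin{proof}
There are $O(R^2)$ matrices in $SL_2(\Z)$ of norm at most $R$, so \eqref{shannon} gives $h\le2\chi$.

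Let $s_1s_2\cdots$ be the limiting word. Put $y_0=e_i^{\,\mathrm t}$ if $s_1=S_i^{\pm1}$, and $y_j=y_0s_1\cdots s_j$. The walk reaches $s_1\cdots s_j$ at time $2j+o(j)$, hence $j^{-1}\log|y_j|\to2\chi$ almost surely and in mean. For $j\ge1$, the vector $y_{j+1}$ is a uniformly chosen child of $y_j$. If $y_j$ has size $(p,q)$, set
\[
u=\frac{p^2-q^2}{p^2+q^2},\qquad v=\frac{2pq}{p^2+q^2},
\]
so that $u^2+v^2=1$. By \eqref{children}, the three possible values of $|y_{j+1}|^2/|y_j|^2$ are $3+2(u+v)$ and $3\pm2(u-v)$. Their product is at most $9(3+2\sqrt2)=(3+3\sqrt2)^2$. Thus $2\chi\le\frac13\log(3+3\sqrt2)$.
\end{proof}

Define
\[
\kappa=\frac13\Big(\frac{59}{54}\log2-\frac1{12}\log3\Big)=0.22192\ldots,\qquad
\alpha=\frac\kappa\chi,\qquad a=1-\alpha .
\]
We have $h/2=0.27465\ldots$ and $h/2\le\chi<0.33$. Hence $\kappa<\chi$ and $\kappa+h/2>0.496>\frac32\chi$. In other words, $\alpha+\delta>3/2$, and
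\begin{equation}\label{key}
0<2a<2\delta-1\le\delta\le1 .
\end{equation}

From now on $n\to\infty$, $L=\log n$, and $X_0\in\Z^2$ is an arbitrary deterministic function of $n$. Times and logarithms of lengths are deterministic functions of $n$ of size $O(L)$. An event is \emph{likely} if its probability tends to one. The symbols $n^{o(1)}$ and $o(L)$ denote deterministic error bounds. For nonnegative random variables we write
\[
U\lesssim V\quad\text{if the event }\{U\le n^\eps V\}\text{ is likely for every fixed }\eps>0 .
\]
By a diagonal argument, this means that $U\le n^{o(1)}V$ on a likely event. By stationarity, an almost sure error $o(t)$, as in \eqref{osel}, is $o(L)$ on a likely event, simultaneously for all $t=O(L)$.

The next lemma extracts from $X_k$ a summand of dimension $\alpha$ along the direction $\theta_k^-$. The construction is a variant of Ostrowski's numeration system.

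\begin{lemma}\label{lem.noise}
Let $0\le r\le\chi k-\eps L$ with $\eps>0$ fixed. There are a $\sigma$-field $\cF$ that contains all the matrices $A_j$, a likely event $\cG$ and a decomposition $X_k=Z+Y$, with $Z$ measurable for $\cF$, such that surely
\begin{equation}\label{strip}
|Y|\le n^{o(1)}e^r,\qquad\operatorname{dist}(Y,\R\theta_k^-)\le n^{o(1)},
\end{equation}
and, uniformly in $y\in\R^2$ and $\sigma\ge0$,
\begin{equation}\label{spread}
\PP\big(\cG,\ |Y-y|\le e^\sigma\mid\cF\big)\le n^{o(1)}e^{-\alpha(r-\sigma)} .
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step I. A numeration system.} With $\gamma_t=A_k\cdots A_{k-t+1}$ we have
\begin{equation}\label{expansion}
X_k=\gamma_kX_0+\sum_{t=1}^k\gamma_{t-1}b_{k-t+1}.
\end{equation}
Write the limit of the walk $\gamma_t$ in syllables, $S_{i_1}^{m_1}S_{i_2}^{m_2}\cdots$, with alternating indices. The $m_j$ are independent and $\PP(m_j=m)=3^{-|m|}$ for $m\neq0$. Let $w_j$ be the product of the first $j$ syllables. Since $\EE|m_j|=3/2$, the walk first reaches $w_j$ at time $3j+o(j)$.

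Put $u_0=e_{i_2}$ and $u_j=w_{j-1}e_{i_j}$ for $j\geq1$. Then $u_{j+1}=2m_ju_j+u_{j-1}$. The numbers $q_j=|u_j\cdot e_{i_1}|$ are strictly increasing and satisfy
\[
q_0=0,\qquad q_1=1,\qquad q_{j+1}=2|m_j|q_j+\zeta_jq_{j-1},
\]
where $\zeta_1=1$ and $\zeta_j=\operatorname{sign}(m_{j-1}m_j)$ for $j\ge2$. The signs $\zeta_2,\zeta_3,\dots$ are fair, independent, and independent of the $|m_j|$. The row $e_{i_1}^{\,\mathrm t}w_j$ has size $(q_{j+1},q_j)$, so $\log q_j=3\chi j+o(j)$.

Whenever $\zeta_j=-1$, place a charge on the index $j$ if $|m_j|\ge2$, and on $j-1$ otherwise. Let $c_j$ be the number of charges on $j$ and put
\[
K_j=\min\{|m_j|,\ 3,\ 2|m_j|-1-c_j\}\ge0,\qquad R_i=q_{i+1}-\sum_{j=1}^iK_jq_j .
\]
Then $R_0=1$ and $R_j-R_{j-1}\ge c_jq_j+\zeta_jq_{j-1}$. When we sum over $j\le i$, each negative term is compensated by its own charge. Almost surely the last $j\le i$ with $\zeta_j=1$ is $i-o(i)$, and therefore
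\begin{equation}\label{gap}
R_i\ge1+\sum_{j\le i,\ \zeta_j=1}q_{j-1}\ge e^{3\chi i-o(i)} .
\end{equation}

\textbf{Step II. Entropy of the digits.} Let $j\ge2$. If $|m_j|=1$, then $K_j=1$, except that $K_j=0$ when $\zeta_{j+1}=-1$ and $|m_{j+1}|=1$. The exception has conditional probability $1/3$. If $|m_j|=2$, then $K_j=2$, except that $K_j=1$ when $\zeta_j=\zeta_{j+1}=-1$ and $|m_{j+1}|=1$. This has conditional probability $1/6$. If $|m_j|\ge3$, then $K_j=3$. Thus $K_j$ takes the values $1,2,3$ with probabilities $\frac{13}{27},\frac5{27},\frac3{27}$.

Given the matrices, let $D_j$ be independent binomial variables with parameters $(K_j,\frac12)$, and let $\pi_j$ be their laws. For $j\geq2$, the mean of $-\log\pi_j(D_j)$ is
\[
\frac{13}{27}\log2+\frac5{27}\cdot\frac32\log2+\frac3{27}\Big(3\log2-\frac34\log3\Big)=3\kappa .
\]
These variables are bounded, stationary and finitely dependent. Hence, almost surely,
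\begin{equation}\label{digits}
\prod_{j\le i}\pi_j(D_j)=e^{-3\kappa i+o(i)} .
\end{equation}

\textbf{Step III. The decomposition.} Let $J=\lfloor r/(3\chi)\rfloor$. On a likely event that depends only on the matrices, $w_J$ is reached before time $k$ and all the errors above that concern the matrices are $o(L)$. Outside this event put $Y=0$ and mark no steps. On it, for each $j\le J$, mark the steps at which $\gamma_t$ first crosses the first $K_j$ edges of the $j$-th syllable. Let $\cF$ be generated by the matrices and the unmarked bits.

Since $S_ie_i=e_i$, a marked step of the $j$-th syllable contributes to \eqref{expansion} its bit times $\operatorname{sign}(m_j)u_j$. The marked steps together contribute
\[
Y=\sum_{j=1}^J\operatorname{sign}(m_j)D_ju_j,
\]
where, given $\cF$, the $D_j$ are distributed as in Step II. Each $u_j$ has the form $\gamma_te_i$ with $t\le3J+o(L)$, and $|\det(\gamma_te_i,\theta_k^-)|\le|\gamma_t^{-1}\theta_k^-|$. So \eqref{strip} follows from the growth of $\|\gamma_t\|$ and \eqref{osel}.

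Let $\cG$ require in addition that \eqref{digits} hold with error $o(L)$ for all $i\le J$. Two digit strings whose last disagreement is at the index $i+1$ give values of $Y$ at distance at least $R_i$. By \eqref{gap}, the condition $|Y-y|\le e^\sigma$ determines all the digits with $j>\sigma/(3\chi)+o(L)$. On $\cG$, these digits have conditional probability at most $n^{o(1)}e^{-\kappa(r-\sigma)/\chi}$. This is \eqref{spread}.
\end{proof}

\section{Estimates for local densities}\label{sec.dens}

We work on the torus $\R^2/n\Z^2$ with Lebesgue measure, and we identify measures on it with periodic measures on the plane. Let $\nu_k$ be the law of $X_k$. We write $B(y,R)$ for a closed disc and $B(R)=B(0,R)$. For a symmetric convex body $E$ of area $|E|$, define the random variables
\[
\rho_k(E)=\frac{\nu_k(X_k+E)}{|E|},\qquad\rho_k(\sigma)=\rho_k\big(B(e^\sigma)\big).
\]
Clearly
\begin{equation}\label{trivial}
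\rho_k(\sigma)\le Ce^{-2\sigma}\qquad\text{for }\sigma\le L.
\end{equation}
Let $\tau(r,u)$ be the rectangle centred at the origin with half-length $e^r$ in the direction $\theta_k^+$ and half-width $e^{r-u}$. It is independent of $X_k$.

If one of the bounds below holds for every deterministic choice of a scale parameter, it holds for all values of that parameter simultaneously. Indeed, it is enough to take a finite net of mesh $\eps L$, since passing to a neighbouring point of the net costs a factor $n^{O(\eps)}$.

Local densities are not affected by small dilations or by the removal of unlikely events.

\begin{lemma}\label{lem.cover}
Let $\cG$ be an event and $\mu=\PP(\cG,\,X_k\in\cdot\,)$. For $K\ge1$,
\begin{equation}\label{cover}
\EE\Big[1_\cG\frac{\nu_k(X_k+KE)}{\mu(X_k+E)}\Big]\le CK^2 .
\end{equation}
In particular, if $\cG$ is likely, then $\nu_k(X_k+n^{o(1)}E)\lesssim\mu(X_k+E)$. The same holds when $E$ depends on $(A_j)_{j>k}$ and $\mu$ is conditioned on these matrices.
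\end{lemma}

\begin{proof}
The left hand side of \eqref{cover} equals $\int\int_{y+KE}\mu(x+E)^{-1}d\mu(x)\,d\nu_k(y)$. Cover $y+KE$ by $CK^2$ translates of $E/2$. Such a translate is contained in $x+E$ for each of its points $x$, so it contributes at most one to the inner integral. The remaining assertions follow by Markov's inequality and by conditioning.
\end{proof}

Now we bound the density of a thin rectangle in two ways. The first one uses the past translations.

\begin{lemma}\label{lem.tube}
If $0\le u\le r\le\min\{\chi k,L\}-\eps L$, then $\rho_k(\tau(r,u))\lesssim e^{au}\rho_k(r)$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem.noise}. Add to $\cG$ the condition that the lines $\R\theta_k^+$ and $\R\theta_k^-$ form an angle of at least $1/L$. This is likely because they are independent and $\omega$ has no atoms. Choose $R=n^{o(1)}e^r$ with $|Y|+2e^r\le R$. Since $R=o(n)$, once $Z$ is given at most one lift of a point $y$ is relevant below.

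By \eqref{strip}, on $\cG$ the condition $X_k\in y+\tau(r,u)$ forces $Z\in B(y,R)$ and confines $Y$ to an $\cF$-measurable disc of radius $n^{o(1)}e^{r-u}$. Also, $Z\in B(y,R)$ implies $X_k\in B(y,2R)$. By \eqref{spread},
\[
\PP\big(\cG,\ X_k\in y+\tau(r,u)\mid(A_j)_{j>k}\big)\le n^{o(1)}e^{-\alpha u}\nu_k(B(y,2R))
\]
for every $y$. Evaluate these two functions of $y$ at $X_k$, apply Lemma~\ref{lem.cover} to both, and divide by the area $4e^{2r-u}$.
\end{proof}

The second bound uses the randomness of the direction. It combines Falconer's Fourier estimate for projections \cite{Fa} with a splitting into high and low frequencies as in \cite{GSW}.

\begin{lemma}\label{lem.proj}
Let $0\le u\le U\le r\le L$ and let $V>0$ be deterministic. If $\rho_k(r-v)\lesssim Ve^{\delta v}$ for all $v\in[u,U]$, then
\[
\rho_k(\tau(r,U))\lesssim\rho_k(\tau(r,u))+V .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem.cover}, the hypothesis also holds for discs of twice the radius. Restrict $\nu_k$ to the set of points at which these bounds hold. We get a measure $\mu$ of mass $1-o(1)$ such that
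\[
\mu(B(y,e^{r-v}))\le n^{o(1)}Ve^{\delta v}e^{2(r-v)}\qquad\text{for all }y\text{ and all }v\in[u,U].
\]
The convolution of $\mu$ with the uniform probability on $B(e^{r-v}/100)$ has integral at most one and is bounded by $n^{o(1)}Ve^{\delta v}$. Parseval's identity gives
\begin{equation}\label{energy}
n^{-2}\sum_{\xi\in n^{-1}\Z^2,\ |\xi|\le2e^{v-r}}|\widehat\mu(\xi)|^2\le n^{o(1)}Ve^{\delta v},\qquad v\in[u,U].
\end{equation}
By \eqref{dim} and Egorov's theorem, there is a likely event $\cH$, depending only on $\theta_k^+$, such that $\PP(\cH,\,\R\theta_k^+\in I)\le n^{o(1)}|I|^\delta$ for all arcs $I$ of length at least $n^{-2}$.

Fix a strictly positive Schwartz function $\varphi$ on $\R$, with integral one and with $\widehat\varphi$ supported in $[-1,1]$. Let $\varphi_v$ be the probability density obtained from $\varphi\otimes\varphi$ by mapping $[-1,1]^2$ linearly onto $\tau(r,v)$, and put $f_v=\mu*\varphi_v$. In coordinates parallel and orthogonal to $\theta_k^+$, the Fourier transform of $\varphi_U-\varphi_u$ is
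\[
m(\xi)=\widehat\varphi(e^r\xi_\parallel)\big[\widehat\varphi(e^{r-U}\xi_\perp)-\widehat\varphi(e^{r-u}\xi_\perp)\big].
\]
It is $O(\min\{1,e^{r-u}|\xi|\})$, and it vanishes unless $|\xi|\le2e^{U-r}$ and $|\xi_\parallel|\le e^{-r}$. For $\xi\neq0$, the last condition restricts $\R\theta_k^+$ to an arc of length $O(e^{-r}/|\xi|)$. Therefore
\[
\EE\big[1_\cH|m(\xi)|^2\big]\le n^{o(1)}\max\{e^u,e^r|\xi|\}^{-\delta}.
\]
Using \eqref{energy} on the disc $|\xi|\le2e^{u-r}$ and on $O(L)$ dyadic annuli, we obtain
\begin{equation}\label{high}
\EE\big[1_\cH\|f_U-f_u\|_2^2\big]\le n^{o(1)}V .
\end{equation}

Given $\theta_k^+$, let $z$ have density $\varphi_U$ and be independent of $X_k$. After an unlikely event is removed, $X_k+z$ has conditional density $f_U$. On the set where $f_U>2f_u+n^\eps V$ we have $f_U\le4(f_U-f_u)^2/(n^\eps V)$. So \eqref{high} yields
\[
f_U(X_k+z)\lesssim f_u(X_k+z)+V .
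\]
The coordinates of $z$ relative to $\tau(r,U)$ have a fixed law, and $\tau(r,U)\subset\tau(r,u)$. The positivity and the decay of $\varphi$ then give
\begin{align*}
f_U(X_k+z)&\gtrsim\frac{\mu(X_k+\tau(r,U))}{|\tau(r,U)|}\gtrsim\rho_k(\tau(r,U)),\\
f_u(X_k+z)&\lesssim\sum_{j\ge0}8^{-j}\,\frac{\nu_k(X_k+2^j\tau(r,u))}{|\tau(r,u)|}\lesssim\rho_k(\tau(r,u)),
\end{align*}
where the last inequality in each line comes from \eqref{cover}.
\end{proof}

We now let the walk run for $T$ more steps. In the rest of this section
\[
\ell=\chi T,\qquad s\ge2T,\qquad r=s+\ell\le(1-\eps)L,\qquad\tau=\tau(r,2\ell),\qquad g=A_{k+T}\cdots A_{k+1}.
\]
We have $\|g^{-1}\|=\|g\|\lesssim e^\ell$ and $|\det(g^{-1}y,\theta_k^+)|\le|y|\,|g\theta_k^+|$. By \eqref{osel}, it is likely that $g^{-1}B(e^s)\subset n^{o(1)}\tau$. Since $|\tau|=4e^{2s}$, Lemma~\ref{lem.cover} gives
\begin{equation}\label{ellipse}
\nu_k\big(X_k+g^{-1}B(4e^s)\big)\lesssim e^{2s}\rho_k(\tau).
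\end{equation}
Moreover, $|X_{k+T}-gX_k|\le3^T\le e^s$. Hence $X_{k+T}\in B(y,e^s)$ forces $X_k\in g^{-1}B(y,2e^s)$, and
\begin{equation}\label{pull}
\PP\big(X_{k+T}\in B(y,e^s)\mid g\big)\le\nu_k\big(x+g^{-1}B(4e^s)\big)\qquad\text{for all }x\in g^{-1}B(y,2e^s).
\end{equation}

Averaging over $g$ should gain a factor $e^{-hT}$, and we prove two versions of this. The first relies on Haagerup's inequality applied to the typical elements of the group, a device also used in \cite{BL}. On functions of mean zero on the torus, the free group acts as on $\ell^2(\Z^2\setminus\{0\})$. The stabilizers are abelian, so this representation is weakly contained in the regular one. Thus \cite[Lemma 1.4]{Ha} gives, for $f$ of mean zero and $c$ supported on words of length at most $T$,
\begin{equation}\label{haagerup}
\Big\|\sum_\gamma c(\gamma)\,f\circ\gamma^{-1}\Big\|_2\le(T+1)^{3/2}\|c\|_{\ell^2}\|f\|_2 .
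\end{equation}

\begin{lemma}\label{lem.bulk}
Let $V\ge n^{-2}e^{2hT}$ be deterministic. If $\rho_k(\tau)^2\lesssim V\rho_k(r)$, then $\rho_{k+T}(s)\lesssim e^{-hT}V$.
\end{lemma}

\begin{proof}
By \eqref{shannon} and \eqref{ellipse}, there is a likely event $\cG$ on which $g$ belongs to a set
\[
\Gamma_0=\{\gamma:\ p_T(\gamma)\le n^{o(1)}e^{-hT},\ \|\gamma\|\le n^{o(1)}e^\ell\}
\]
and the left hand side of \eqref{ellipse} is at most $n^{o(1)}e^{2s}(V\rho_k(r))^{1/2}$. Choose $R=n^{o(1)}e^r$ so that $B(e^r)+\gamma^{-1}B(2e^s)\subset B(R)$ for all $\gamma\in\Gamma_0$, and put
\[
f(y)=\Big(\frac{\nu_k(B(y,R))}{|B(R)|}\Big)^{1/2},\qquad
q(y)=\frac{\PP(\cG,\ X_{k+T}\in B(y,e^s))}{|B(e^s)|}.
\]
Then $\|f\|_2=1$, so the mean $\bar f$ of $f$ is at most $1/n$. If a value $\gamma$ of $g$ contributes to $q(y)$, some point $x\in\gamma^{-1}B(y,2e^s)$ is a value of $X_k$ allowed by $\cG$. Using \eqref{pull} at this point, we find
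\[
q\le n^{o(1)}V^{1/2}\sum_{\gamma\in\Gamma_0}p_T(\gamma)\,f\circ\gamma^{-1}\le n^{o(1)}V^{1/2}\big(n^{-1}+|M|\big),
\]
where $M=\sum_{\gamma\in\Gamma_0}p_T(\gamma)(f-\bar f)\circ\gamma^{-1}$. By \eqref{haagerup}, $\|M\|_2^2\le n^{o(1)}e^{-hT}$.

Fix $\eps'>0$ and let $Q=\{q>n^{\eps'}e^{-hT}V\}$. Since $V^{1/2}/n\le e^{-hT}V$, we have $q^2\le n^{o(1)}VM^2$ on $Q$. Consequently $\int_Qq\le n^{-\eps'+o(1)}$. Now $q$ is the density, on $\cG$, of $X_{k+T}+z$, where $z$ is independent and uniform in $B(e^s)$. So $\cG'=\cG\cap\{X_{k+T}+z\notin Q\}$ is likely, and for every $y$
\[
\PP\big(\cG',\ X_{k+T}\in B(y,e^s)\big)\le|B(2e^s)|\,n^{\eps'}e^{-hT}V .
\]
We conclude by Lemma~\ref{lem.cover}, since $\eps'$ is arbitrary.
\end{proof}

The second version separates nearly parallel directions from transversal ones, in the manner of the broad--narrow argument of \cite{BG}.

\begin{lemma}\label{lem.edge}
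Let $\Delta\ge0$ and $s+\Delta\le\min\{\chi(k+T),L\}-\eps L$. If $\rho_k(\tau)\lesssim V_1$ and $\rho_{k+T}(s+\Delta)\lesssim V_2$, with $V_1,V_2$ deterministic, then
\[
\rho_{k+T}(s)\lesssim e^{-hT}V_1+e^{2\ell+2a\Delta}V_2 .
\]
\end{lemma}

\begin{proof}
Write $X=X_{k+T}$ and $\theta=\theta_{k+T}^-$. Apply Lemma~\ref{lem.noise} at time $k+T$, with $s+\Delta$ in place of $r$, to get $X=Z+Y$. Choose $R=n^{o(1)}e^{s+\Delta}$ with $2|Y|+e^s\le R$. Add to $\cG$ the likely conditions
\begin{gather}
p_T(g)\le n^{o(1)}e^{-hT},\qquad\|g\|\le n^{o(1)}e^\ell,\qquad|g^{-1}\theta|\le n^{o(1)}e^{-\ell},\label{good1}\\
\nu_k\big(X_k+g^{-1}B(4e^s)\big)\le n^{o(1)}e^{2s}V_1,\qquad\nu_{k+T}(B(Z,2R))\le n^{o(1)}R^2V_2 .\label{good2}
\end{gather}
Primes will denote an independent copy of all these objects. By Markov's inequality and Lemma~\ref{lem.cover}, it suffices to prove that
\begin{equation}\label{pair}
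\PP\big(\cG,\ \cG',\ X'\in B(X,e^s)\big)\le n^{o(1)}e^{2s}\big(e^{-hT}V_1+e^{2\ell+2a\Delta}V_2\big).
\end{equation}

\textbf{Case I.} The angle between $\R\theta$ and $\R\theta'$ is less than $e^{-2\ell}$. Then \eqref{good1} gives $|g'^{-1}\theta|\le n^{o(1)}e^{-\ell}$. Let $D$ be the linear map that multiplies $\theta$ by $e^\ell$ and $\theta^\perp$ by $e^{-\ell}$. Both $g^{-1}D$ and $g'^{-1}D$ have determinant one and norm $n^{o(1)}$. So the integer matrix $g^{-1}g'$ has norm $n^{o(1)}$. Given the first copy, this leaves $n^{o(1)}$ values of $g'$, each of probability at most $n^{o(1)}e^{-hT}$. For each of them, \eqref{pull} and \eqref{good2} bound the conditional probability of $\cG'\cap\{X'\in B(X,e^s)\}$ by $n^{o(1)}e^{2s}V_1$. This gives the first term of \eqref{pair}.

\textbf{Case II.} The angle is at least $e^{-2\ell}$. Condition on $\cF$ and $\cF'$. The event in \eqref{pair} requires $Z'\in B(Z,R)$, and only one lift of $Z'$ is relevant. By \eqref{strip}, $Y$ must lie in two strips of width $n^{o(1)}e^s$ with directions $\theta$ and $\theta'$. Hence it lies in a given disc of radius $n^{o(1)}e^{s+2\ell}$. Once $Y$ is known, $Y'$ must lie in a given disc of radius $e^s$. By \eqref{spread}, the conditional probability is at most $n^{o(1)}e^{2\ell-2\alpha\Delta}$.

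Finally, $\PP(Z'\in B(Z,R)\mid Z)\le\nu_{k+T}(B(Z,2R))$. For the values of $Z$ allowed by \eqref{good2}, this is at most $n^{o(1)}e^{2s+2\Delta}V_2$. The product of the two bounds is the second term of \eqref{pair}.
\end{proof}

\section{Proofs of lower and upper bounds for the mixing time}\label{sec.mix}

First we prove the lower bound.

\begin{lemma}\label{lem.lower}
If $X_0=0$ and $t=O(L)$, it is likely that $X_{2t}$ belongs to a deterministic set of at most $n^{o(1)}e^{2Ht}$ points.
\end{lemma}

\begin{proof}
We have
\[
X_{2t}=A_{2t}\cdots A_{t+1}\Big(X_t+\sum_{j=t+1}^{2t}(A_j\cdots A_{t+1})^{-1}b_j\Big).
\]
By \eqref{expansion} and the identity $\|\gamma^{-1}\|=\|\gamma\|$, the integer vector in parentheses has norm $\lesssim e^{\chi t}$. By \eqref{shannon}, the matrix in front is likely to lie in a set of $n^{o(1)}e^{ht}$ elements. This leaves $n^{o(1)}e^{(2\chi+h)t}$ possibilities.
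\end{proof}

For the upper bound fix a small $\eta>0$ and set
\[
T=\lfloor\eta L\rfloor,\qquad\ell=\chi T,\qquad\Delta=\frac{2\ell}{\delta-2a},\qquad\sigma_0=2T,\qquad\sigma_1=\sigma_0+\ell+\Delta .
\]
By \eqref{key}, $\Delta\ge2\ell$. All these quantities are at most $C\eta L$ with $C$ absolute, and we take $\eta$ so small that $\sigma_1\le L/2$. Define
\begin{gather*}
\psi(\sigma)=(1-\delta)\sigma-(2\delta-1)\max\{\sigma_1-\sigma,0\},\\
\Lambda_k(\sigma)=e^{4\Delta-Hk-\psi(\sigma)},\qquad\Lambda_*=n^{-2}e^{4\ell}.
\end{gather*}
The function $\psi$ has slope $\delta$ below $\sigma_1$ and the smaller slope $1-\delta$ above it. We will use the identities
\begin{equation}\label{ident}
H=(1+\delta)\chi,\qquad hT=2\delta\ell,\qquad hT+(1-\delta)\ell=HT .
\end{equation}

\begin{lemma}\label{lem.upper}
Let $k\geq0$ be a multiple of $T$ with $Hk\le2L-\sigma_1$. Then
\begin{equation}\label{claim}
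\rho_k(\sigma)\lesssim\max\{\Lambda_k(\sigma),\Lambda_*\}\qquad\text{for }\sigma_0\le\sigma\le L.
\end{equation}
For $\sigma\le\sigma_1$ the maximum equals $\Lambda_k(\sigma)$.
\end{lemma}

\begin{proof}
The last assertion holds because $\Lambda_k(\sigma)\ge e^{4\Delta-Hk-\sigma_1}\ge\Lambda_*$ for $\sigma\le\sigma_1$.

Two ranges of \eqref{claim} follow from \eqref{trivial}. If $\sigma\ge L-2\ell$, then $e^{-2\sigma}\le\Lambda_*$. If $\sigma\ge\chi k-2\Delta$, then
\[
Hk+\psi(\sigma)\le(1+\delta)(\sigma+2\Delta)+(1-\delta)\sigma\le2\sigma+4\Delta,
\]
so $e^{-2\sigma}\le\Lambda_k(\sigma)$. In particular, \eqref{claim} holds for $k=0$.

We argue by induction, noting that the number of steps is bounded in terms of $\eta$. Assume \eqref{claim} at time $k$, and consider the time $k+T$ and a scale $s$. Passing to subsequences, we may suppose that the same case below occurs for all $n$. We may also suppose that
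\[
\sigma_0\le s<\min\{L-2\ell,\ \chi(k+T)-2\Delta\}.
\]
Put $r=s+\ell$ and $\tau=\tau(r,2\ell)$. Then $r\le\min\{\chi k,L\}-\ell$, so Lemma~\ref{lem.tube} applies. In particular,
\begin{equation}\label{crude}
\rho_k(\tau)\lesssim e^{2a\ell}\rho_k(r).
\end{equation}

\textbf{Case I.} Assume that $s\ge\sigma_0+\ell$, and let $V=\max\{e^{-(1-\delta)\ell}\Lambda_k(s),\Lambda_*\}$. The induction hypothesis and the slopes of $\psi$ give
\[
\rho_k(r-v)\lesssim
\begin{cases}
Ve^{(1-\delta)v},&0\le v\le\ell,\\
Ve^{\delta v-(2\delta-1)\ell},&\ell\le v\le2\ell .
\end{cases}
\]
Since $2a<2\delta-1$, both expressions are at most $Ve^{(\delta-a)v}$. For $u\in[0,2\ell]$, apply Lemma~\ref{lem.proj} with $U=2\ell$ and with $e^{-au}V$ in place of $V$, and then apply Lemma~\ref{lem.tube}. We get
\begin{equation}\label{balance}
\rho_k(\tau)\lesssim e^{au}\rho_k(r)+e^{-au}V,
\end{equation}
simultaneously for all $u\in[0,2\ell]$.

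If $1\le V/\rho_k(r)\le e^{4a\ell}$, choose $u$ so that the two terms in \eqref{balance} are equal. If the ratio is larger, use \eqref{crude}. If it is smaller, take $u=0$ and recall that $\rho_k(r)\lesssim V$. In all three situations
\[
\rho_k(\tau)^2\lesssim V\rho_k(r).
\]
As $V\ge\Lambda_*\ge n^{-2}e^{2hT}$, Lemma~\ref{lem.bulk} and \eqref{ident} give
\[
\rho_{k+T}(s)\lesssim e^{-hT}V\le\max\{\Lambda_{k+T}(s),\Lambda_*\}.
\]

\textbf{Case II.} Assume that $s<\sigma_0+\ell$. Now $r$ and $s+\Delta$ are below $\sigma_1$, where $\psi$ has slope $\delta$. By \eqref{crude}, the induction hypothesis and \eqref{key},
\[
\rho_k(\tau)\lesssim e^{(2a-\delta)\ell}\Lambda_k(s)\le e^{-(1-\delta)\ell}\Lambda_k(s)=:V_1 .
\]
The scale $s+\Delta\ge\sigma_0+\ell$ has already been treated at time $k+T$, so
\[
\rho_{k+T}(s+\Delta)\lesssim e^{-\delta\Delta}\Lambda_{k+T}(s)=:V_2 .
\]
Lemma~\ref{lem.edge} applies because $s+\Delta\le\min\{\chi(k+T)-\Delta,L/2\}$. By \eqref{ident} and the choice of $\Delta$, both $e^{-hT}V_1$ and $e^{2\ell+2a\Delta}V_2$ are equal to $\Lambda_{k+T}(s)$. This completes the induction.
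\end{proof}

We can now prove the main result. As in \cite{BL}, the spectral gap removes the remaining factor $n^{O(\eta)}$.

\begin{proof}[Proof of Theorem~\ref{teo.cutoff}]
Let $X_0=0$ and $t=\lfloor(1-\eta)L/H\rfloor$. By Lemma~\ref{lem.lower}, $X_{2t}$ is likely to lie in a set of $o(n^2)$ vertices, so its distance to the uniform law tends to one. This distance does not increase with time, and $\eta$ is arbitrary. Hence
\[
\liminf_{n\to\infty}\frac{t_n(\eps)}L\ge\frac2H .
\]

Now take any sequence of starting points, and let $k$ be the largest time allowed in Lemma~\ref{lem.upper}. Then $2L-\sigma_1-HT\le Hk\le2L$. Since $\psi(\sigma_0)\ge-\sigma_1$, there is an absolute constant $C$ such that
\[
\nu_k(\{X_k\})\le\pi e^{2\sigma_0}\rho_k(\sigma_0)\le n^{-2+C\eta}
\]
on a likely event. Let $\mu$ be the restriction of $\nu_k$ to the vertices of mass at most $n^{-2+C\eta}$. It has total mass $m=1-o(1)$, and $\|\mu\|_{\ell^2}\le n^{-1+C\eta/2}$ for the counting measure. By Theorem~\ref{teo.eig} and the Cauchy--Schwarz inequality,
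\[
\big\|(\mathcal A/8)^j\mu-mn^{-2}\big\|_{\ell^1}\le n\Big(\frac{\sqrt3}2\Big)^j\|\mu\|_{\ell^2}\le\Big(\frac{\sqrt3}2\Big)^jn^{C\eta/2}.
\]
This tends to zero for $j=\lceil4C\eta L\rceil$. Thus the distance from $\nu_{k+j}$ to the uniform law tends to zero. The time $k+j$ does not depend on the starting points, so we may choose the worst one for each $n$. Therefore
\[
\limsup_{n\to\infty}\frac{t_n(\eps)}L\le\frac2H+4C\eta,
\]
and the theorem follows by letting $\eta\to0$.
\end{proof}

\end{document}
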